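# Almost all orientably regular maps are chiral

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of orientably regular maps of genus between $2$ and $g$ is $g^{(1/4+o(1))\log_2 g}$, and the proportion of them that are reflexible tends to $0$ faster than any power of $g$. We also find the exact constants in the growth of regular dessins, of quasiplatonic surfaces and of finite $d$-generator groups.

## 1. Introduction

Logarithms are to base $2$ unless a base is shown.

Jones and Mačaj [JM] enumerate the regular maps whose automorphism groups act primitively on the vertices. In their affine case, a congruence decides between a reflexible map and a chiral pair. We take up enumeration and chirality with no restriction on the group. Conder [C] has called "whether chirality is more prevalent than reflexibility" the most important unanswered question about regular maps.

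**Previous results.** Infinitely many genera carry no chiral orientably regular map [CST], although such maps exist for every hyperbolic type [CHNS]. Chirality is generic among all maps, with no symmetry assumed [DN]. Chen and Tang [CT] recently showed that it is generic among orientably regular maps with group $A_n$ or $S_n$.

Mann [M] and Lubotzky [L] showed that the number of $d$-generator groups of order at most $x$ has growth type $x^{\log x}$. Schlage-Puchta and Wolfart [SW] obtained growth type $g^{\log g}$ for regular dessins and quasiplatonic surfaces. The same type holds for normal subgroups of all virtually nonabelian free groups (see [BS]). These results leave the constant in the exponent open, so they do not separate chiral from reflexible maps. For $d$-generator groups of order $p^n$, Jaikin-Zapirain [J] gave the bounds $p^{(d-1)n^2/4+o(n^2)}$ and $p^{(d-1)n^2/2+o(n^2)}$.

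**Theorem A.** *The number of orientably regular maps of genus between $2$ and $g$ is*
$$g^{(1/4+o(1))\log g}.$$
*There is an absolute $\delta>0$ such that, for large $g$, at most $g^{(1/4-\delta)\log g}$ of them are reflexible. Both statements also hold for maps with at most $g$ edges.*

**Theorem B.** *Fix $d\ge2$.*

1. *The number of $d$-generator groups of order at most $x$ is $x^{((d-1)/2+o(1))\log x}$.*
2. *For a fixed prime $p$, the number of $d$-generator $p$-groups of order at most $p^n$ is $p^{((d-1)/2+o(1))n^2}$.*
3. *The numbers of regular dessins and of quasiplatonic surfaces of genus between $2$ and $g$ are both $g^{(1/2+o(1))\log g}$.*

By [CST], chirality cannot prevail in every individual large genus, so the cumulative count is the appropriate one. Our proof gives $\delta=10^{-17}$. We do not determine the true constant for reflexible maps.

Both theorems follow from a count of normal subgroups. Let $F_d$ be free of rank $d$, and put
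$$\Delta=\langle s,x\mid s^2\rangle,\qquad \Delta^*=\langle r_0,r_1,r_2\mid r_0^2,r_1^2,r_2^2,(r_0r_2)^2\rangle .$$

**Theorem C.** *Let $\Gamma=F_d$ and $\kappa=(d-1)/2$, or let $\Gamma=\Delta$ and $\kappa=1/4$.*

1. *For $y\le2^n$, the logarithm of the number of normal subgroups of $\Gamma$ of index $y$ is at most*
$$\kappa\sum_p\frac{(\log y_p)^2}{\log p}+o(n^2),$$
*where $y_p$ is the $p$-part of $y$.*
2. *$\Gamma$ has at least $p^{(\kappa-o(1))n^2}$ normal subgroups of $p$-power index at most $p^n$. Here $p$ is any fixed prime for $F_d$, and $p=2$ for $\Delta$.*
3. *For large $n$, the group $\Delta^*$ has at most $2^{(1/4-\delta)n^2}$ normal subgroups of index at most $2^n$.*

As in [L], we build finite quotients one normal factor at a time. Sections 2–4 bound the number of extensions at each step. Section 5 sums these bounds using the class size and centraliser order of an involution. Section 6 shows that a reflection forces a loss of order $n^2$. Section 7 gives the lower bound.

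## 2. Extensions

Throughout, $\Gamma$ is $F_d$, $\Delta$ (with $d=2$) or $\Delta^*$ (with $d=3$), and $G=\Gamma/N$ has order at most $2^n$. Constants in $O(\cdot)$ depend only on $\Gamma$. Terms $o(\cdot)$ refer to $n\to\infty$. They may depend on fixed parameters, but are uniform in $G$ and in the modules considered.

We use the following results. The first two depend on the classification of finite simple groups.

- **(F1)** A nonabelian finite simple group $T$ and its Schur multiplier are $2$-generated, and there are at most two such $T$ of each order. Two Sylow $2$-subgroups of $T$ meet trivially [MZ], so $|T|_2^2\le|T|$.
- **(F2)** If $M$ is a faithful simple module for a finite group $Q$, then $\dim H^2(Q,M)\le18.5\dim M$ [GKKL].
- **(F3)** A finite irreducible subgroup of $\mathrm{GL}_k(\overline{\mathbb F}_2)$ has a normal subgroup, of index bounded in terms of $k$, with no composition factor of order $2$. This is immediate from [LP, Theorem 0.2].

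A chief series of $G$ has $o(n)$ nonabelian factors. Indeed, these factors have distinct centralisers in $\Gamma$, so only boundedly many have order below any fixed bound.

Let $M$ be a $G$-module of order a power of the prime $p$, and put
$$W(N,M)=\operatorname{Hom}_\Gamma(N,M).$$
Pushing out along $w\in W(N,M)$ gives an extension $G_w$ of $G$ by $M$, with a homomorphism $\Gamma\to G_w$ that restricts to $w$ on $N$.

Suppose $A=N'/N$ is normal in $G$ and acts trivially on $M$. Its preimage $\tilde A_w$ in $G_w$ is a central extension of $A$, on which $\Gamma$ acts by conjugation. Extensions of $w$ to elements of $W(N',M)$ correspond to $\Gamma$-invariant complements to $M$ in $\tilde A_w$. For a subgroup $U\le W(N,M)$, let $U'$ be its preimage in $W(N',M)$ under restriction.

If $A$ and $M$ are vector spaces, we write $a$ and $m$ for their dimensions. A *cocycle* is a family of linear maps $z_g:A\to M$ ($g\in\Gamma$) with $z_{gh}=gz_h+z_gh$. It describes the module extension $g(u,\mu)=(gu,g\mu+z_gu)$.

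**Lemma 1.**

(a) *If $p\nmid|A|$, then $|U|\le|U'|$. If $A$ is a nonabelian minimal normal subgroup, then $|U|\le|M|^2|U'|$.*

(b) *If $A$ is a simple module, or if every $\tilde A_w$ is abelian, then $|U|\le|\operatorname{Hom}(A,M)|^{d+2}|U'|$.*

(c) *Let $A$ and $M$ be elementary abelian $p$-groups, and let $U_0$ consist of the $w\in U$ for which $\tilde A_w$ has exponent $p$. Each $w\in U_0$ defines a module extension of $A$ by $M$. If a space $\mathcal Z$ contains all cocycles of these extensions, then*
$$\dim U-\dim U'\le\dim(U/U_0)+\dim\mathcal Z-am .$$

(d) *In (c), if $A$ is a cyclic module and either $p$ is odd or every $\tilde A_w$ is abelian, then $\dim U/U_0\le m$.*

*Proof.* (a) In the coprime case there is a unique complement. If $A=T^j$, the obstruction to a complement is an equivariant map $H_2(T)^j\to M$, which is determined on one factor. A complement, if it exists, is the derived subgroup and so is invariant.

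(b) There are three successive obstructions, each additive in $w$. The first is the commutator map, which for simple $A$ is determined by pairing with one nonzero vector. The second lies in $\operatorname{Ext}_{\mathbb Z}(A,M)$, and the third in $H^1(\Gamma,\operatorname{Hom}(A,M))$. The first two take at most $|\operatorname{Hom}(A,M)|$ values each, and the third at most $|\operatorname{Hom}(A,M)|^d$.

(c) For $p=2$ the group $\tilde A_w$ is already a module. For odd $p$, use the Baer addition $u+u'=uu'[u',u]^{1/2}$. If the resulting module splits, then $N'$ acts trivially on it, so $\tilde A_w$ is abelian and $w$ extends. We thus get a linear map from $U_0$ to $\mathcal Z$ modulo coboundaries, whose kernel is the image of $U'$. The coboundaries have dimension $am-\dim\operatorname{Hom}_\Gamma(A,M)$, and the kernel of $U'\to U$ is $\operatorname{Hom}_\Gamma(A,M)$.

(d) The $p$-th power map is a module homomorphism $A\to M$, and is determined on a generator. ∎

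Suppose $M$ is simple, or is centralised by a fixed subgroup of finite index in $\Gamma$. Then $\log|W(C_\Gamma(M),M)|$ is at most a constant times $\log|M|$. In the first case this follows from (F2) and inflation–restriction. In the second, $C_\Gamma(M)$ has boundedly many generators. Lemma 1(a),(b), applied along a chief series, now gives
$$\log|W(N,M)|\le(d+2)\,n\operatorname{rk}M+o(n)\log|M|, \tag{1}$$
where $\operatorname{rk}$ is the rank as an abelian group.

## 3. A normal series

Fix $p$ and a large integer $L$. From now on, $\varepsilon$ denotes any quantity of the form $O(1/L)+o(1)$.

Choose a normal subgroup $H_1$ of finite index in $\Gamma$ that centralises every $\Gamma$-module of order at most $p^{L^2}$. By (F3), we may also assume that its image under any irreducible representation of $\Gamma$ over $\overline{\mathbb F}_2$ of degree at most $L$ has no composition factor of order $2$. Put $H_{i+1}=[H_i,H_i]H_i^p$, and let $K$ be the image of $H_3$ in $G$.

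We shall use the following observation.

> $(*)$ If $M$ is elementary abelian and $H_2$ centralises both $M$ and a normal subgroup $A\le K$ of $G$, then $\tilde A_w$ is central in $\tilde K_w$.

Indeed, $H_2$ acts on $\tilde A_w$ through the elementary abelian group $\operatorname{Hom}(A,M)$, so $H_3$ acts trivially.

**Lemma 2.** *$K$ has a series of normal subgroups of $G$ whose factors have the following types.*

- **(I)** *Chief factors of $G$ that are not $p$-groups.*
- **(II)** *Abelian $p$-groups centralised by $H_2$. Their ranks sum to at most $\varepsilon n$.*
- **(III)** *Cyclic $\mathbb F_p\Gamma$-modules of dimension greater than $L$, centralised by $H_2$.*
- **(IV)** *$p$-groups $A$ with a unique maximal $\Gamma$-invariant subgroup $Z_A$. Here $H_1$ centralises $Z_A$, the simple module $A/Z_A$ has dimension greater than $L^2$, and both $[A,A]$ and $A/[A,A]$ are elementary abelian.*

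*Proof.* We find the bottom factors, pass to the quotient, and repeat. Let $Z$ be the group of $p$-elements of $K$ centralised by $H_1$. It is central in $K$. If $Z=K$, take $K$ as a last factor, of type (II) and bounded rank. Otherwise let $Y/Z\le K/Z$ be a minimal normal subgroup of $G/Z$.

If $Y/Z$ is abelian of order prime to $p$, its unique lift to $Y$ has type (I).

If $Y/Z$ is nonabelian, then $[Y,Y]$ is a central product of quasisimple groups. Components conjugate under $H_1$ have the same centre, so $[Y,Y]\cap Z$ has rank at most $2|\Gamma:H_1|$. This gives a factor of type (II) below one of type (I). The case occurs $o(n)$ times.

Suppose $Y/Z$ is a $p$-group centralised by $H_1$. Then $H_1$ acts on $Y$ through $\operatorname{Hom}(Y/Z,Z)$. Hence $H_2$ centralises $Y$, and $Y$ is abelian. An element of $Y\setminus Z$ generates a module $A$ not centralised by $H_1$, so $|A|>p^{L^2}$. The modules $p^iA/p^{i+1}A$ are cyclic, with nonincreasing dimensions. Those of dimension greater than $L$ have type (III). The remaining $p^iA$ has rank at most $L$, and we give it type (II). This case occurs at most $n/L^2$ times.

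Finally, suppose $Y/Z$ is a $p$-group not centralised by $H_1$. Its dimension then exceeds $L^2$. Choose $A\le Y$ normal in $G$ and minimal subject to $A\not\le Z$. Every proper invariant subgroup of $A$ lies in $Z_A=A\cap Z$, so $A=[A,H_1]$. Since $A/Z_A$ is elementary abelian and $Z_A$ is central, $[A,A]$ is elementary abelian. For $B=A/[A,A]$ we have $pB=[pB,H_1]=0$. So $A$ has type (IV). ∎

## 4. Bounding the space of extensions

In this section $M$ is an $\mathbb F_pG$-module.

### Constraints from involutions

The following data are used only when $p=2$ and $\Gamma\ne F_d$. In all other cases, omit them and all conditions involving them, and take $U=W(N,M)$.

Let $V=\langle s\rangle\le\Delta$ or $V=\langle r_0,r_2\rangle\le\Delta^*$. Fix:

- an involution $s\in V$;
- a Sylow $2$-subgroup $P$ of $G$ containing the image of $V$;
- a subgroup $C\le C_P(s)$;
- a subspace $M_0$ with $(1+s)M\le M_0\le M^s$, where $M^s$ denotes the fixed space.

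Let $U=U(C,M_0)$ be the space of $w\in W(N,M)$ such that $w(g^{-1}g^s)\in M_0$ for every $g\in C_\Gamma(M)$ that maps into $C$.

Let $P_0\le P$ be normalised by $V$, and put $C_0=C\cap P_0$. For $A\trianglelefteq G$ and $1\ne v\in V$, define
$$B_v(A)=\{h^{-1}h^v:h\in P_0\}\cap A,\qquad D(A)=C_0\cap A.$$
Writing $\pi$ for the map $G\to G/A$, we have
$$\frac{|P_0\cap A|}{|B_v(A)|}=\frac{|C_{P_0}(v)|}{|C_{\pi P_0}(v)|}\ge1,\qquad
\frac{|P_0\cap A|}{|D(A)|}=\frac{|P_0:C_0|}{|\pi P_0:\pi C_0|}\ge1. \tag{2}$$
For the first identity, note that the fibres of $\pi$ on the orbit $v^{P_0}$ have size $|B_v(A)|$.

If $A$ centralises $M$ and $w\in U$, then in $\tilde A_w$:

> **(3)** Each $u\in B_v(A)$ has a lift with $\tilde u\tilde u^v=1$. Each lift of $u\in D(A)$ satisfies $\tilde u^{-1}\tilde u^s\in M_0$.

For the first assertion, take $\tilde u=\tilde h^{-1}\tilde h^v$. The second follows from the definition of $U$ and from $(1+s)M\le M_0$. For the same reason, $U'=U(\pi C,M_0)$, so these statements can be iterated along a series.

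A *marked module* is a $\Gamma$-module $A$ over $\mathbb F_p$ or $\overline{\mathbb F}_p$, with subspaces $B_v\le A^v$ and $D\le A^s$. We extend scalars on $M$ when necessary. Let $\mathcal Z(A)$ be the space of cocycles satisfying
$$z_v(B_v)\le(1+v)M\quad(1\ne v\in V),\qquad z_s(D)\le M_0,$$
and put
$$f(A)=\dim\mathcal Z(A)-am.$$
We mark an elementary abelian normal subgroup $A$ by the spans of the sets $B_v(A)$ and by $D(A)$. By (3), Lemma 1(c) then applies with $\mathcal Z=\mathcal Z(A)$.

### Commutators in characteristic 2

The term $\dim U/U_0$ need not be small, because $A$ may carry many invariant quadratic maps. The next lemma avoids this term.

**Lemma 3.** *Let $p=2$, and let $A\trianglelefteq G$ be an elementary abelian $2$-group centralising $M$. Suppose $A$ has a unique maximal submodule, with quotient $S$, and that the sets $B_v(A)$ are subspaces. Then $A\otimes\overline{\mathbb F}_2$ has a filtration by submodules whose factors $A_l$, with the induced markings, satisfy*
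$$\dim U-\dim U'\le\sum_l f(A_l)+\frac{am}{\dim S}+m.$$
*If $A$ is simple, the $A_l$ are its absolutely simple constituents.*

*Proof.* A bar denotes extension of scalars to $\overline{\mathbb F}_2$. Let $\Phi$ be the Frobenius map of $\bar A$, which squares coordinates in a basis of $A$. It commutes with $\Gamma$. "Quadratic" means homogeneous of degree $2$. The additive quadratic maps are then the linear maps composed with $\Phi$.

*Step 1: extending scalars.* The group $N'/\bigcap_{w\in U}\ker w$ is a central extension of $A$ by an elementary abelian $2$-group. Ordered products of lifts of a basis give it a bilinear factor set. Pushing out, we can write $\tilde A_w=A\times M$, with a bilinear factor set $\psi_w$ and action
$$g(u,\mu)=(gu,\;g\mu+\zeta_{w,g}(u)).$$
Each $\zeta_{w,g}$ is quadratic, since its polarisation $\psi_w(gu,gu')+g\psi_w(u,u')$ is bilinear. All these data are linear in $w$. The squaring map is $q_w(u)=\psi_w(u,u)$, and its polarisation $\omega_w$ is the commutator map. Both are equivariant.

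A quadratic map over $\mathbb F_2$ is determined by its values on $\mathbb F_2$-points. So the same formulas define a $\Gamma$-group $\bar A\times\bar M$ for every $w\in\bar U$. By (3),
$$\zeta_{w,v}(u)+q_w(u)\in(1+v)\bar M\quad(u\in\bar B_v),\qquad \zeta_{w,s}(u)\in\bar M_0\quad(u\in\bar D). \tag{4}$$
An element $y\in N'$, with image $y_0\in A$, acts on $\tilde A_w$ as an inner automorphism. After extension of scalars, this says
$$\zeta_{w,y}(u)=\omega_w(y_0,\Phi u)\qquad(u\in\bar A). \tag{5}$$

*Step 2: the filtration.* Write $\bar S=S_1\oplus\dots\oplus S_e$, where the $S_l$ are pairwise nonisomorphic simple modules permuted cyclically by $\Phi$. Let $Y$ be a minimal submodule of $\bar A$ with image $S_1$. It has a unique simple quotient, namely $S_1$. Put
$$X_0=0,\qquad X_l=Y+\Phi X_{l-1},\qquad A_l=\Phi X_l/\Phi X_{l-1}\qquad(1\le l\le e).$$
Then $X_e=\bar A$, and $A_l$ has the unique simple quotient $\Phi S_l$. Counting composition factors of $\bar M$ gives
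$$\sum_l\dim\operatorname{Hom}_\Gamma(A_l,\bar M)\le m. \tag{6}$$

Let $\mathcal U_l$ be the vector space of pairs $(w,\varphi)$ such that $w\in\bar U$, $\omega_w(\bar A,Y)=0$, and $\varphi:X_l\to\bar M$ is a quadratic map whose graph is an invariant subgroup. Invariant complements correspond to extensions of $w$, so $\dim\mathcal U_e\le\dim U'$. Also
$$\dim U-\dim\mathcal U_0\le\dim\operatorname{Hom}_\Gamma\bigl(Y,\operatorname{Hom}(\bar A,\bar M)\bigr)\le\frac{am}{\dim S},$$
because all the $S_l$ have the same composition multiplicity in $\operatorname{Hom}(\bar A,\bar M)$.

*Step 3: induction.* Let $(w,\varphi)\in\mathcal U_{l-1}$. Invariance of the graph gives $\zeta_{w,y}(X_{l-1})=0$ for all $y\in N'$. By (5), $\omega_w(\bar A,\Phi X_{l-1})=0$, and therefore $\omega_w(\bar A,X_l)=0$. So $q_w$ is additive on $X_l$. It vanishes on $X_{l-1}$, and hence defines an element of $\operatorname{Hom}_\Gamma(A_l,\bar M)$.

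Restrict to the subspace where this element is zero. There $\psi_w$ is alternating on $X_l$, so $\varphi$ extends to a quadratic map on $X_l$ with polarisation $\psi_w$. The maps
$$u\longmapsto\zeta_{w,g}(u)+g\varphi(u)+\varphi(gu)$$
are additive and quadratic on $X_l$, and vanish on $X_{l-1}$. They define a cocycle on $A_l$, which lies in $\mathcal Z(A_l)$ by (4). Its class depends linearly on the pair, and vanishes exactly when the pair comes from $\mathcal U_l$.

The kernel of $\mathcal U_l\to\mathcal U_{l-1}$ is $\operatorname{Hom}_\Gamma(A_l,\bar M)$. As in Lemma 1(c), we obtain
$$\dim\mathcal U_{l-1}-\dim\mathcal U_l\le\dim\operatorname{Hom}_\Gamma(A_l,\bar M)+f(A_l).$$
Sum over $l$ and use (6). ∎

### The main estimate

**Proposition 4.** *Suppose $M$ is simple or $m\le L^2$. There are marked modules $A_i$, of dimensions $a_i$, such that*
$$\dim U\le\sum_if(A_i)+\varepsilon nm,$$
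$$\sum a_i\le\log_p|G|_p,\qquad \sum(a_i-\dim B_{v,i})\le\log|C_P(v)|,\qquad \sum(a_i-\dim D_i)\le\log|P:C|.$$
*If $p$ is odd, the $A_i$ are some of the factors of a normal series of $G$. If $m>L^2$, they are some of the factors of a chief series, certain of which are replaced by their absolutely simple constituents.*

*Proof.* Put $K_1=K\cap C_G(M)$. Since $|C_G(M):K_1|$ is bounded, the argument for (1) shows that the space $W$ attached to the quotient $G/K_1$ has dimension $o(n)m$. If $m\le L^2$, then $K_1=K$, and we use the series of Lemma 2. Otherwise we use a $G$-chief series of $K_1$.

When markings are required, let $J$ be the smallest normal subgroup of $K_1$ such that $K_1/J$ has no composition factor of order $2$. Take $P_0=P\cap J$. Then $P_0$ covers every factor of the series that is a $2$-group. By the choice of $H_1$, it also centralises every abelian $2$-chief factor of $G$ whose absolutely simple constituents have dimension at most $L$.

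We remove the factors one at a time from the bottom, replacing $(G,U)$ by $(G/A,U')$. The inequalities for the markings follow by telescoping (2). It remains to bound the errors, meaning the contributions other than the $f(A_i)$.

Factors of types (I) and (II) contribute $\varepsilon nm$ in total, by Lemma 1(a),(b) and $(*)$. A factor of type (III) has error at most $m\le am/L$, by Lemma 1(c),(d) and $(*)$.

If $m>L^2$, an abelian $p$-chief factor with $a\le L$ has no error. Indeed, the values of the $p$-th power map span a submodule of $M$ of dimension at most $a^2<m$, so they vanish. We treat abelian $p$-chief factors with $a>L$ as type (IV), with $Z_A=1$.

Now let $A$ have type (IV), and put $S=A/Z_A$. By $(*)$, the preimage of $Z_A$ is central in $\tilde A_w$. Thus the derived subgroup of $\tilde A_w$ is elementary abelian, and so is the preimage of $[A,A]$. We can therefore remove $[A,A]$ without error, and assume that $A$ is elementary abelian. It is a cyclic module, so for odd $p$ the error is at most $m$.

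Let $p=2$ and $e=\dim\operatorname{End}_\Gamma(S)$. The commutator maps lie in $\operatorname{Hom}_\Gamma(S,\operatorname{Hom}(S,M))$, which has dimension at most $em$. If $\dim S>eL$, the error is at most $em+m\le2am/L$.

If $\dim S\le eL$, then $P_0$ centralises $S$. Let $Z_0\le Z_A$ be the common kernel of the squaring maps $q_w$ ($w\in U$), which are additive on $Z_A$. We remove $Z_0$ without error. For $h\in P_0$ and $u\in A$, write $hu=u+z$ with $z\in Z_A$. Then
$$q_w(u)=q_w(hu)=q_w(u)+q_w(z),$$
so $z\in Z_0$. Hence $P_0$ centralises $A/Z_0$. The map $h\mapsto h^{-1}h^v$ is then a homomorphism on the subgroup where its value lies in $A/Z_0$, so each $B_v(A/Z_0)$ is a subspace. Lemma 3 applies, with error at most $2am/L$.

The errors sum to $\varepsilon nm$. ∎

## 5. Proof of Theorem C(1)

### The counting scheme

We count series $\Gamma=N_0>\dots>N_h$ of normal subgroups of index at most $2^n$. For $\Gamma\ne F_d$ we include a choice of $P$ in the final quotient, and use its images in the earlier quotients.

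The *shape* of a series records the orders and kinds of its factors, together with the boundedly many integer parameters per step introduced below. There are $2^{O(n\log n)}$ shapes. Fix one. The *cost* of a step is the logarithm of the largest number of ways to perform it, given the earlier steps. In this section all series are chief series.

The following choices have total cost $o(n^2)$, and we ignore them from now on.

- Lifting $P$ through a factor $A$ can be done in at most $|A|$ ways.
- A step with nonabelian factor $A=T^j$ is determined by $A$ and a homomorphism $\Gamma\to\operatorname{Aut}A$, since $N_i=N_{i-1}\cap C_\Gamma(A)$. As $|\operatorname{Aut}A|\le|A|^2j!$, it costs $O(\log|A|\log n)$.
- For an abelian factor, there are at most $2^n$ choices of the simple module $M$ for the current quotient. There are only boundedly many if $|M|$ is bounded.

Given $M$, the next subgroup is the kernel of a surjective $w\in W(N,M)$, where $N$ is the current subgroup. By (1), all steps with $p>p_0$ together cost $O(n^2/\log p_0)+o(n^2)$. We let $n\to\infty$, then $L\to\infty$, then $p_0\to\infty$. So it suffices to treat a fixed prime.

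### Free groups, and odd primes for $\Delta$

For $F_d$ we have $f(A)=(d-1)am$. If the current quotient has $p$-part $p^k$, Proposition 4 bounds the cost by $((d-1)km+\varepsilon nm)\log p$. The sum of the products $km$ is at most half the square of the final value of $k$. This proves the claim for $F_d$.

For $\Delta$ and odd $p$ we have $f(A)=a^+m^-+a^-m^+$, where the signs refer to the eigenspaces of $s$. Let $k^\pm$ be the sum of the $a^\pm$ over the abelian $p$-chief factors of the current quotient. Then $\sum f(A_i)$ is at most the increase of $k^+k^-$ at this step. The final value of $k^+k^-$ is at most $(\log_p y_p)^2/4$, as required.

### The prime 2

Put $\rho_v(X)=\dim(1+v)X$ for a module $X$ and an involution $v$. Write
$$\rho=\rho_s(M),\qquad\beta=\dim M_0,\qquad\gamma=m-\beta,$$
so that $\beta,\gamma\ge\rho$.

**Lemma 5.** *The maps $z_s$, for $z\in\mathcal Z(A)$, form a space of dimension at most*
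$$\lambda(A)=\rho a+(\beta-\rho)(a-\dim B_s)+(\gamma-\rho)(a-\dim D).$$

*Proof.* Put $\alpha=\rho_s(A)$ and $H(X)=X^s/(1+s)X$. The map $z_s$ commutes with $s$, and so induces a map $H(A)\to H(M)$. Decomposing into free and trivial $\langle s\rangle$-modules shows that the maps inducing zero form a space of dimension $\rho a+\alpha(m-2\rho)$.

Modulo the image of $M_0$, the induced map kills $D$. This allows at most $(\gamma-\rho)(a-\alpha-\dim D)$ dimensions. An induced map with values in the image of $M_0$ kills $B_s$. This allows at most $(\beta-\rho)(a-\alpha-\dim B_s)$ more. The three terms sum to $\lambda(A)$. ∎

For $\Delta$ we therefore have $f(A)\le\lambda(A)$, and Proposition 4 gives
$$\dim U(C,M_0)\le\rho\log|P|+(\beta-\rho)\log|C_P(s)|+(\gamma-\rho)\log|P:C|+\varepsilon nm. \tag{7}$$

For each quotient in the series, define
$$c_v=\log|C_P(v)|,\qquad b_v=\log|P|-c_v.$$
By (2), both are nondecreasing along the series. We include them in the shape, along with the numbers $\rho_v(M)$. For $C=C_P(s)$, inequality (7) reads
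$$\dim U(C_P(s),M_0)\le\beta c_s+\gamma b_s+\varepsilon nm. \tag{8}$$

**Lemma 6.** *Let $\Gamma$ be $\Delta$ or $\Delta^*$. Consider a step whose factor is an $\mathbb F_2$-module $M$, and which increases $b_s$ by $\beta$ and $c_s$ by $\gamma$. Its cost is at most*
$$\beta\gamma-\rho(m-\rho)+2+\max_{\dim M_0=\beta}\dim U(C_P(s),M_0).$$

*Proof.* Let $\tilde P$ be the preimage of $P$ in $G_w$. The set of $\mu\in M$ with $\mu s$ conjugate to $s$ in $\tilde P$ has $2^\beta$ elements. It lies in $M^s$, since $(\mu s)^2=1$.

This set contains the subspace of all $\tilde g^{-1}\tilde g^s$ with $\tilde g$ lying over $C_P(s)\cap C_G(M)$, and that subspace contains $(1+s)M$. Enlarge it to a subspace $M_0\le M^s$ of dimension $\beta$. Then $w\in U(C_P(s),M_0)$.

There are at most $4\cdot2^{(\beta-\rho)(\gamma-\rho)}$ possible $M_0$, and $(\beta-\rho)(\gamma-\rho)=\beta\gamma-\rho(m-\rho)$. ∎

Call the increase in $b_sc_s$ at a step its *budget*. It equals $\beta c_s+\gamma b_s+\beta\gamma$. By (8) and Lemma 6,
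$$\text{cost}\le\text{budget}-\rho(m-\rho)+\varepsilon nm. \tag{9}$$
The budgets are nonnegative. Their sum is the final value of $b_sc_s$, which is at most $(\log y_2)^2/4$. This proves Theorem C(1). ∎

## 6. Proof of Theorem C(3)

Now $\Gamma=\Delta^*=V*\langle r_1\rangle$. A normal subgroup is generated by its intersection with $[\Gamma,\Gamma]$, which has index $8$ in $\Gamma$, and at most three further elements. At the price of a factor $2^{O(n)}$ and of replacing $n$ by $n+3$, we count only subgroups of $[\Gamma,\Gamma]$. All series will pass through $[\Gamma,\Gamma]$.

### The previous bounds still hold

Write $V=\langle s,t\rangle$, where $s$ is any of its three involutions. The subgroup $\Delta_s=\langle s,tr_1\rangle$ has index $2$ and is isomorphic to $\Delta$. A $\Gamma$-equivariant map is $\Delta_s$-equivariant. Hence the bounds for odd primes carry over, by summing over the $\Delta_s$-composition factors of $M$. Inequality (7) carries over for modules of bounded dimension. Here and below, for such modules we apply Proposition 4 with its parameter increased as necessary.

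For an $\mathbb F_2$-module $M$, put
$$X(A)=\dim\operatorname{Hom}_V(A,M)+\dim\operatorname{Hom}_{\langle r_1\rangle}(A,M)-am\ \le\ \dim\operatorname{Hom}_\Gamma(A,M).$$
If $z_s=0$, the relations $t^2=1$ and $st=ts$ force $z_t\in\operatorname{Hom}_V(A,M)$. Therefore
$$f(A)\le\lambda(A)+X(A). \tag{10}$$
If $M$ is simple with $m>L^2$, only chief factors isomorphic to $M$ can have $X(A)>0$. They contribute at most $nm/L^2$ in Proposition 4.

Thus (7)–(9) hold for $\Delta^*$, for each choice of $s$, whenever $M$ is simple or of bounded dimension. The total cost is at most $n^2/4+\varepsilon n^2$. We must save a fixed multiple of $n^2$.

### Two local savings

Let $M$ be a cyclic $\mathbb F_2\Gamma$-module with $m\ge100$, either simple or of bounded dimension. Call $M$ *degenerate* if $\rho_v(M)\le m/100$ for some involution $v\in V$, and *nondegenerate* otherwise.

**Lemma 7.**

(a) *If $\rho_t(M)\le m/100$, then $\dim W(N,M)\le(c_t/2+0.06n+\varepsilon n)m$.*

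(b) *If $M$ is nondegenerate and $A$ is a cyclic $\mathbb F_2\Gamma$-module, then $X(A)\le m-am/400$.*

*Proof.* The coinvariants of a cyclic module have dimension at most $1$.

(a) Put $\xi=\rho_t(M)+1\le m/50$. We have $m-1\le\rho_s(M)+\rho_t(M)+\rho_{r_1}(M)$, and each term is at most $m/2$. So $M^s$ and $M^{r_1}$ have dimension at most $m/2+\xi$.

For any marked $A$, each of $z_s$ and $z_{r_1}$ therefore ranges over at most $a(m/2+\xi)$ dimensions. Let $B$ be the $V$-submodule generated by $B_t$, and let $b$ be its dimension. If $z_s=0$, then $z_t$ is $V$-linear and maps $B$ into $(1+t)M$. It ranges over at most $b\xi+(a-b)(m/2+\xi)$ dimensions. Hence
$$f(A)\le(a-\dim B_t)\,m/2+3a\xi.$$
Apply Proposition 4 with $C=1$.

(b) Let $\tau$ be the minimal number of generators of $A$ over $V$. It is the dimension of the $V$-coinvariants, so $\tau-1\le\rho_{r_1}(A)\le a/2$. In particular $j=a-2\tau+2\ge0$. In the same way $\rho_{r_1}(M)\ge m/4-1$. Thus
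$$am-\dim\operatorname{Hom}_{\langle r_1\rangle}(A,M)=\rho_{r_1}(A)\bigl(m-2\rho_{r_1}(M)\bigr)+a\rho_{r_1}(M)\ge(\tau-1)m+(m/4-1)j.$$

Filter $A$ with $\tau$ nonzero cyclic $V$-modules as factors. At least $(3\tau-a)/2\ge(a-3j)/4$ of them have dimension at most $2$. On each of these some involution of $V$ acts trivially, so its space of $V$-maps to $M$ has dimension at most $m-m/100$. Hence
$$\dim\operatorname{Hom}_V(A,M)\le\tau m-(a-3j)m/400.$$
Subtracting gives $X(A)\le m-am/400+j(3m/400-m/4+1)$, and the last term is not positive. ∎

### Reductions

Set $\theta=10^{-7}$. The odd-order abelian steps cost at most $(n-\log|G|_2)^2/(4\log3)+\varepsilon n^2$ in total. We first dispose of three classes of final quotients $G$.

- If $\log|G|_2<(1-\theta)n$, the total cost is at most $((1-\theta)/4+\varepsilon)n^2$.
- Otherwise, if some $b_v$ or $c_v$ is less than $0.45n$, take $s=v$. The total cost is at most $(0.2475+\theta^2+\varepsilon)n^2$.
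- If an abelian $2$-chief factor $M$ has dimension $m>\theta n$, then cyclicity gives an $s$ with $\rho_s(M)\ge m/4-1/2$. For large $n$, inequality (9) saves at least $\theta^2n^2/6$.

Assume none of these holds. By (F1), the logarithms of the $2$-parts of the nonabelian chief factors then sum to at most $\theta n$.

Take the series of Lemma 2 for $p=2$, with $L^2\ge2000$. We refine each factor $A$ of type (IV) as follows. Let $\sigma=\dim A/Z_A$, and choose conjugates $y_1,\dots,y_\sigma$ of one element that form a basis modulo $Z_A$. Then $Z_A$ is normally generated by at most $4\sigma$ elements:

- the square $y_1^2$;
- the commutators $[y_1,y_i]$ for $i>1$;
- the $3\sigma$ discrepancies that arise on expressing each $y_i^{r_j}$ in this basis.

Indeed, modulo these elements, $A$ is generated by $\sigma$ central elements of order at most $2$. Since $Z_A$ has exponent at most $4$, it has a series of at most $8\sigma$ cyclic $\mathbb F_2\Gamma$-modules.

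Call these modules, and the factors of type (III), *bounded factors*. They are centralised by $H_2$ and have dimension at most $|\Gamma:H_2|$. Call the simple modules $A/Z_A$ *large factors*.

Every chief factor has $2$-part at most $2^{\theta n}$. So, after cutting at most one factor of type (II) in two, the refined series has a term $K_0$ with
$$n/25\le\log|K_0|_2\le n/20.$$
We count $G$ using a chief series above $K_0$ and the refined series inside $K_0$. At every step inside $K_0$, all $b_v$ and $c_v$ lie between $0.4n$ and $0.55n$. Such a step, with factor a $2$-group $M$, therefore has budget at least $0.4n\log|M|$.

A bounded factor has boundedly many possible module structures. A factor of type (II) has at most $|M|^{1+3\operatorname{rk}M}$. By (1), the steps of type (II) thus have total cost $\varepsilon n^2$.

Fix $s$. All factors mentioned in the next three cases lie in $K_0$.

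### Case 1: the degenerate factors and those of type (II) have total logarithmic order at least $\theta n$

By Lemma 7(a), a degenerate step costs at most $(0.335+\varepsilon)nm$. Comparing with the budgets, we save at least $(0.06\theta-\varepsilon)n^2$.

### Case 2: the nondegenerate large factors have total dimension $Q\ge2\theta n$

Let $M$ be one of them, and apply Proposition 4 and (10) at its step. Let $A$ be an earlier large factor.

If $A$, or its set of constituents, occurs among the $A_i$, it contributes $X(A)\le-am/500$ by Lemma 7(b). If it does not occur, the bound on $\sum a_i$ falls by $a$. This lowers the bound on $\sum\lambda(A_i)$ by $\rho a\ge am/100$.

So (8) improves by at least $am/500$ for each such $A$. Every large factor has dimension at most $\theta n$. Summing over pairs, we save at least
$$Q(Q-\theta n)/1000\ge\theta^2n^2/500.$$

### Case 3: neither of these holds

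The large factors now have total dimension less than $3\theta n$. Allowing for one factor of type (IV) cut by $K_0$, the number $\nu$ of bounded factors satisfies
$$\nu\le8(3\theta+\theta)n+n/L\le33\theta n$$
for large $L$. Those of dimension below $100$ have total dimension at most $3300\theta n$. The nondegenerate bounded factors therefore have total dimension
$$Q\ge n/25-3304\theta n\ge n/30.$$

Let $M$ be one of them. To bound $U(C_P(s),M_0)$ at its step, remove the earlier factors inside $K_0$ one at a time, taking $P_0=P$. All of them centralise $M$. Their contributions are as follows.

- A bounded factor contributes at most $\lambda(A)+2m-am/400$, by $(*)$, Lemma 1(c),(d), inequality (10) and Lemma 7(b).
- A large factor contributes at most $5am$, by Lemma 1(b).
- Factors of types (I) and (II) contribute $\varepsilon nm$ in total.

Apply (7) to the remaining quotient $G/K_0$, with $C$ the image of $C_P(s)$. By (2), its main terms and the terms $\lambda(A)$ add up to at most $\beta c_s+\gamma b_s$.

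So (8) improves by $m(R/400-81\theta n)$, where $R$ is the total dimension of the earlier bounded factors. Summing over $M$, we save at least
$$\frac{Q^2}{800}-\frac{81\theta n^2}{20}-o(n^2)\ge9\cdot10^{-7}n^2$$
for large $n$.

In every case the total cost is at most $(1/4-\theta^2/500+\varepsilon)n^2$. Choose $L$ large and then $n$ large. Since $\theta^2/500=2\cdot10^{-17}$, Theorem C(3) holds for every $\delta<2\cdot10^{-17}$. ∎

## 7. Proof of Theorem C(2)

If $\Gamma=F_d$, put $F=\Gamma$ and let $x$ be one of its free generators. If $\Gamma=\Delta$, put $F=\langle x,x^s\rangle$, which is free of rank $d=2$ and has index $2$. Let $I$ be the augmentation ideal of $\mathbb F_pF$. Let $D_i=\{g\in F:g-1\in I^i\}$, and let $\gamma_i$ be the lower central series of $F$.

We use the following classical facts (see [MKS, Ch. 5] and [La]).

- $\gamma_i/\gamma_{i+1}$ is free abelian of rank $\mu_i\sim d^i/i$.
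- $\gamma_i\le D_i$, and the image of $\gamma_i$ in $D_i/D_{i+1}$ has dimension $\mu_i$.
- $\dim D_i/D_{i+1}=\mu_i+O(d^{i/2})$.
- $[D_i,D_i]D_i^p\le D_{2i}$.

**Almost free sections.** Fix $T$, and put $\Lambda=\mathbb F_p\Gamma/I^T\mathbb F_p\Gamma$. It has dimension $|\Gamma:F|\sum_{j<T}d^j$. For large $i$, set
$$N_0=\gamma_iD_{i+T},\qquad Y=N_0/D_{i+T}.$$
Then $Y$ is a $\Lambda$-module, and
$$\dim Y\ge\sum_{j<T}\mu_{i+j},\qquad\log_p|\Gamma:N_0|\le\sum_{j<i}\mu_j+o(\mu_i)=O(\mu_i).$$

For $F_d$, the module $Y$ is generated by $\nu_i=\mu_i$ elements. For $\Delta$ it is generated by $\nu_i=\mu_{i-1}\sim\mu_i/2$ elements. To see this, let $u$ run through a basis of $\gamma_{i-1}/\gamma_i$. The commutators $[u,x]$ and their conjugates by $s$ generate $\gamma_i/\gamma_{i+1}$, and hence generate $Y$ as a module.

In both cases, comparing dimensions shows that there is a surjection $\Lambda^{\nu_i}\to Y$ whose kernel $R$ has dimension $o(\nu_i)$.

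**Many modules with few generators.** Fix a power $q$ of $p$ and an integer $h\ge2$, with $h=2$ if $\Gamma=\Delta$. Put $T=hq$. For a large multiple $k$ of $T$, let $X=\mathbb F_p^k$ be the direct sum of $h$ blocks of equal size.

Let $x$ act on each block so that it is a free $\mathbb F_p[C_q]$-module. Let the other $d-1$ generators act by arbitrary block upper unitriangular matrices. For $\Delta$ this respects $s^2=1$, because $h=p=2$.

Each resulting module is killed by $I^T$ and is generated by $k/q$ elements. The centraliser of $x$ has order at most $p^{k^2/q}$. So the number of isomorphism classes is at least
$$p^{(d-1)(1-1/h)k^2/2\,-\,k^2/q}. \tag{11}$$

**From modules to normal subgroups.** Take the least $i$ with $\nu_i\ge k/q$, so that $\mu_i=O(k/q)$. For each $X$, choose a surjection $\Lambda^{\nu_i}\to X$, and let $X'$ be the quotient of $X$ by the image of $R$. Then $X'$ is a quotient of $Y$. Hence $X'\cong N_0/N$ for a normal subgroup $N$ of $\Gamma$, of $p$-power index at most $p^{k+O(k/q)}$.

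The subgroup $N$ determines $X'$. Given $X'$, the module $X$ is determined by $dk\cdot o(k)$ further matrix entries. So the number of subgroups $N$ is at least (11) divided by $p^{o(k^2)}$. Letting $q\to\infty$, and also $h\to\infty$ for $F_d$, proves Theorem C(2). ∎

## 8. Proofs of Theorems A and B

By Theorem C(1),(2), the groups $F_d$ and $\Delta$ have $2^{(\kappa+o(1))n^2}$ normal subgroups of index at most $2^n$. The corresponding count for $p$-power index in $F_d$ follows in the same way. A finite $d$-generator group $G$ is the quotient of $F_d$ by at least one and at most $|G|^d$ normal subgroups. This proves Theorem B(1),(2).

Orientably regular maps correspond to normal subgroups $N$ of finite index in $\Delta$ with $s\notin N$ [JS]. The index is twice the number of edges. The map is reflexible exactly when $N$ is normal in $\Delta^*$, where $\Delta=\langle r_0r_2,r_1r_2\rangle$. Regular dessins correspond to normal subgroups of finite index in $F_2$.

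In genus $g\ge2$, the Riemann–Hurwitz formula places the index between $2(g-1)$ and $84(g-1)$. The subgroups built in Section 7 lie in $D_i$. Their valencies therefore tend to infinity with $i$, so they have genus at least $2$ for large $i$. Constant factors in the index do not affect our asymptotics. Theorem A and the count of dessins follow.

Finally, a quasiplatonic surface $\mathcal S$ carries at least one regular dessin. It carries at most $|\operatorname{Aut}\mathcal S|^2$ up to isomorphism, since each is determined by a pair of automorphisms. This proves Theorem B(3). ∎

Theorem C(1) also describes the typical map. For every $\eta>0$, almost all orientably regular maps of genus between $2$ and $g$ have an automorphism group whose order has odd part at most $g^\eta$.
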